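\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\numberwithin{equation}{section}

\newcommand{\X}{\mathfrak X}
\newcommand{\BM}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\MC}{\mathcal M}
\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathbf E}
\newcommand{\La}{\Lambda}
\newcommand{\vp}{\varphi}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\RE}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}

\begin{document}

\title[McKay graphs for association schemes]{On the diameters of McKay graphs for commutative association schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A commutative association scheme carries two dual families of graphs. For the scheme of a finite group these are the Cayley graphs of conjugacy classes and the McKay graphs, and simple groups give primitive schemes. We prove that in every primitive commutative scheme on $n$ points, the graphs of both families have diameter bounded by a fixed power of $\log n$, apart from exceptions which come from elementary abelian groups. We also show that in an arbitrary symmetric scheme, a very small spectral gap forces an abelian Cayley graph to appear in a section. No automorphisms are assumed, and the classification of finite simple groups is not used.
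\end{abstract}

\maketitle

\section{Introduction}

For a finite group $G$ with a character $\alpha$, the {\it McKay graph} $\MC(G,\alpha)$ is the directed graph on ${\rm Irr}(G)$ in which each $\chi$ is joined to the constituents of $\alpha\chi$. Liebeck, Shalev and Tiep \cite{LST1} conjectured that
\begin{equation}\label{lst}
\diam\MC(G,\alpha)\le C\frac{\log|G|}{\log\alpha(1)}
\end{equation}
when $G$ is non-abelian simple and $\alpha$ is irreducible and nontrivial, in analogy with the theorem of Liebeck and Shalev \cite{LS} on Cayley graphs of conjugacy classes. The conjecture has since been proved, in \cite{LST2} for alternating groups and in \cite{LT} for groups of Lie type. These proofs treat the simple groups family by family. In this paper we show that polylogarithmic bounds for both kinds of diameter have a common cause, which is present even when there is no group.

An {\it association scheme} $\X$ on a set $X$ of size $n\ge2$ is a partition of $X\times X$ into {\it relations} such that the diagonal is a relation (the trivial one), the transpose of a relation is a relation, and the complex matrices which are constant on each relation form an algebra $\BM$. The scheme is {\it commutative} if $\BM$ is commutative, and {\it primitive} if every nontrivial relation is connected as a directed graph. Primitive commutative schemes are the simple objects of the ``group theory without groups'' of Bannai and Ito \cite{BI}. They have not been classified, and many have no nontrivial automorphisms.

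Let $\X$ be commutative. Then $\BM$ has a basis of primitive idempotents, the trivial one being the projection onto the constants. If $P_R$ is the adjacency matrix of a relation $R$ divided by its valency, and $E$ is a primitive idempotent, write
\[
P_RE=\vp_E(R)E.
\]
Let $\MC(\X,E)$ be the directed graph on the primitive idempotents in which $E_1$ is joined to those $E_2$ which occur in the entrywise product $E\circ E_1$. We call it the {\it McKay graph} of $E$; it is also known as the Krein graph or representation diagram.

The basic example is $X=G$, with a relation $\{(x,y):yx^{-1}\in g^G\}$ for each conjugacy class. Here the $\vp_E(R)$ are the character ratios $\chi(g)/\chi(1)$, the graphs $\MC(\X,E)$ are the usual McKay graphs, and $\X$ is primitive exactly when $G$ is simple. Other examples come from multiplicity-free permutation groups and distance-regular graphs.

Our main result is a bound for these generalized character ratios.

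\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. Let $\X$ be a primitive commutative association scheme on $n$ points, $R$ a nontrivial relation and $E$ a nontrivial primitive idempotent. Then one of the following holds.
\begin{itemize}
\item[{\rm (i)}] $\RE\vp_E(R)\le1-c(\log n)^{-200}$.
\item[{\rm (ii)}] The set $X$ can be identified with $\F_p^d$, for some prime $p$, in such a way that $R$ is a Cayley graph and the image of $E$ is spanned by additive characters. Moreover $\RE\vp_E(R)\le1-c(p\log n)^{-2}$.
\end{itemize}
\end{theorem}

This has the following consequence for diameters.

\begin{corol}\label{cor}
There is an absolute constant $C$ such that, with $\X$, $R$ and $E$ as in Theorem \ref{main},
\begin{itemize}
\item[{\rm (i)}] $\diam R\le C(\log n)^{201}$, unless $R$ is a Cayley graph of an elementary abelian group;
\item[{\rm (ii)}] $\diam\MC(\X,E)\le C(\log n)^{201}$, unless the image of $E$ is spanned by characters of an elementary abelian group structure on $X$.
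\end{itemize}
In particular, both bounds hold whenever $n$ is not a prime power.
\end{corol}

Part (i) is the analogue for commutative schemes of Babai's conjecture \cite{BS} that Cayley graphs of simple groups have polylogarithmic diameter (see \cite{EMST} for recent work on that conjecture). It applies, for example, to all orbital graphs of primitive multiplicity-free permutation groups.

The exceptions are necessary, as the polygon with $p$ vertices shows. The bounds are also best possible apart from the values of the exponents. Indeed, in the Johnson scheme on the $k$-subsets of a $(2k+1)$-set, with the usual $R$ and $E$, both diameters equal $k$ and $1-\vp_E(R)$ is about $2/k$, while $k$ has order $\log n$. Since this $E$ has rank $2k$, the example also shows that the literal analogue of \eqref{lst} is false for schemes.

We are not aware of an earlier polylogarithmic bound for primitive commutative schemes in general. The closest result is Pyber's theorem \cite{Py} that distance-regular graphs other than polygons have logarithmic diameter. On the dual side, Martin and Williford \cite{MW} proved that there are only finitely many $Q$-polynomial schemes with a given first multiplicity greater than $2$. In the presence of a transitive group, the principle that large diameter comes from tori appears in \cite{BFT, Ge, TT}; the diameter results there concern graphs of diameter at least $n^{\epsilon}$.

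Our method also applies without primitivity. A {\it section} of a scheme is a quotient of the scheme induced on a block of imprimitivity. The {\it spectral gap} of a connected undirected relation $R$ is the least nonzero eigenvalue of $I-P_R$. A scheme is {\it symmetric} if all its relations are; any commutative scheme can be symmetrized, which replaces $\vp_E(R)$ by its real part.

\begin{theorem}\label{general}
There is an absolute constant $c>0$ with the following property. Let $\X$ be a symmetric association scheme on $n$ points, and let $\gamma$ be the least nonzero value of $1-\vp_E(R)$, over all $R$ and $E$. If $\gamma<c(\log n)^{-200}$, then some section of $\X$ has a relation which is a connected Cayley graph of an abelian group, with spectral gap $\gamma$.
\end{theorem}

We have not tried to optimize the exponent $200$. For the scheme of a simple group, a short separate argument gives the exponent $1$. Let $l(G)\le\log_2|G|$ denote the maximal length of a chain of subgroups of $G$.

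\begin{theorem}\label{groups}
Let $G$ be a finite non-abelian simple group and $\alpha$ a nontrivial irreducible character of $G$. Then
\[
\frac{\RE\alpha(g)}{\alpha(1)}\le1-\frac1{128\,l(G)}\quad\hbox{for all }1\ne g\in G,
\]
and $\diam\MC(G,\alpha)\le\lceil512\,l(G)\log|G|\rceil$.
\end{theorem}

The ratio bound has the right order for alternating groups, as $l(\mathsf A_m)<2m$ by \cite{Ba}. Much more is known using the classification \cite{Gl, LT}; the interest of Theorem \ref{groups} is that it avoids it.

Here is an outline of the paper. In Section \ref{prel} we embed $X$ in a sphere by means of $E$, so that a ratio close to $1$ corresponds to a relation with short edges. Section \ref{transport} contains the main step: short edges admit an approximate parallel transport, with errors depending only polynomially on $\log n$. In Section \ref{abelian} we make this transport exact for a shortest relation, obtain an abelian group, and prove Theorem \ref{general}. Theorem \ref{main} and Corollary \ref{cor} follow in Section \ref{prim}, and Theorem \ref{groups} in Section \ref{simple}.

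\section{Preliminaries and spherical embeddings}\label{prel}

Throughout, $\La=\log n+2$. The constants implied by $O(\cdot)$ and $\ll$ are absolute, and $\Ex$ denotes an average or an expectation. The general facts on schemes that we use can be found in \cite[Chapter II]{BI} and \cite[Chapter 2]{BCN}.

Let $\X$ be commutative. Write $\operatorname{rel}(x,y)$ for the relation containing $(x,y)$, and $R(x)=\{y:(x,y)\in R\}$. The fact that $\BM$ is a commutative algebra gives the following.
\begin{itemize}
\item[(S1)] The set of pairs $(\operatorname{rel}(x,w),\operatorname{rel}(y,w))$, $w\in X$, depends only on $\operatorname{rel}(x,y)$.
\item[(S2)] For any triple $(x,y,w)$ there exists $z$ with $\operatorname{rel}(x,z)=\operatorname{rel}(y,w)$ and $\operatorname{rel}(z,w)=\operatorname{rel}(x,y)$.
\end{itemize}
The primitive idempotents are Hermitian, and $E(y,x)/E(x,x)=\vp_E(R)$ for $(x,y)\in R$. The sets $R\cup R^{\mathsf T}$ form a symmetric scheme, the {\it symmetrization} of $\X$. Its primitive idempotents are the real $E$, together with the sums $E+\bar E$ for non-real $E$, and its ratios are the $\RE\vp_E(R)$.

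From now until the end of Section \ref{abelian}, assume that $\X$ is symmetric. For a nontrivial primitive idempotent $E$, the matrix $\Phi=E/E(x,x)$ is the Gram matrix of unit vectors $u_x$ ($x\in X$) spanning a Euclidean space $V$, and $\sum_xu_x=0$. We call $u$ a {\it spherical embedding}. The {\it length} of a relation $R$ is the common value $r$ of $|u_x-u_y|$ for $(x,y)\in R$; thus $\vp_E(R)=1-r^2/2$.

If $K\in\BM$ is a stochastic matrix, then $K\Phi$ is a multiple of $\Phi$. Hence for all $x$,
\begin{equation}\label{mean}
\sum_zK(x,z)u_z=\kappa u_x,\qquad\hbox{where }\ \kappa=1-\tfrac12\sum_zK(x,z)|u_z-u_x|^2
\end{equation}
does not depend on $x$. Note that any nonnegative function of $|u_z-u_x|$ which is positive at $0$ defines such a $K$ after division by a constant.

We first show that $X$ has approximate tangent spaces of small dimension. This plays a role similar to that of the finite-dimensionality of spaces of harmonic functions in Kleiner's proof \cite{Kl} of Gromov's theorem.

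\begin{lem}\label{tangent}
For each $o\in X$ there is a subspace $U_o\le V$ of dimension at most $8\La$ such that, whenever $u_x,u_y$ lie within distance $s$ of $u_o$, the distance from $u_y-u_x$ to $U_o$ is $O(\La^2s|u_y-u_x|)$.
\end{lem}

\begin{proof}
For $\xi\in V$, let $F(\xi)$ be the mean of $u_z$ when $z\in X$ is chosen with probability proportional to $\exp(2\La\ip\xi{u_z})$. By \eqref{mean}, $F(u_x)=\kappa u_x$ for all $x$. For $\xi=u_x$ the entropy of this distribution is
\[
\log\sum_z\exp(2\La\ip{u_x}{u_z})-2\La\kappa\ \ge\ 2\La(1-\kappa).
\]
It is also at most $\log n$, so $\kappa\ge1/2$.

The derivative $F'(\xi)$ is $2\La$ times the covariance operator of $u_z$, so it is positive semidefinite of trace at most $2\La$. The second derivative is $4\La^2$ times the third central moment, so it has norm $O(\La^2)$. Integrating from $u_x$ to $u_y$, and writing $v=u_y-u_x$, we get
\[
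|(\kappa I-F'(u_o))v|\ll\La^2s|v|.
\]
Let $U_o$ be the sum of the eigenspaces of $F'(u_o)$ with eigenvalue at least $1/4$. Then $\dim U_o\le8\La$, and $\kappa I-F'(u_o)\ge\frac14I$ on $U_o^\perp$. The result follows.
\end{proof}

The next lemma says that a linear function which changes along a short edge also fluctuates at every larger scale.

\begin{lem}\label{kernel}
Let $x\in X$ and $0<\rho\le1/\La$. Choose $z\in X$ with probability $K(x,z)$ proportional to $\exp(-|u_z-u_x|/\rho)$. Then $\Ex u_z=\kappa u_x$ with $0\le1-\kappa\le\La^2\rho^2/2$. If $v=u_y-u_x$ satisfies $|v|\le\rho$, then
\[
|\ip v\xi|\le\frac{4|v|}\rho\,\Ex|\ip{u_z-\kappa u_x}\xi|\qquad\hbox{for all }\xi\in V\otimes\mathbb C.
\]
\end{lem}

\begin{proof}
The probability that $|u_z-u_x|>t\rho$ is at most $\min(1,ne^{-t})$. Hence
\[
\Ex|u_z-u_x|^2\le\rho^2(\log^2n+2\log n+2)\le\La^2\rho^2,
\]
and the first assertion follows from \eqref{mean}. In particular $\kappa\ge1/2$. For the second assertion, note that
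\[
\kappa v=\sum_z\bigl(K(y,z)-K(x,z)\bigr)(u_z-\kappa u_x),
\]
and that $|K(y,z)-K(x,z)|\le(e^{|v|/\rho}-1)K(x,z)\le2|v|\rho^{-1}K(x,z)$.
\end{proof}

Finally we need a property of the trace norm $\|\cdot\|_1$ (the sum of the singular values). It expresses the fact that this convex function has a corner at every operator which is not of full rank, as $|t|$ has at $t=0$.

\begin{lem}\label{corner}
Let $W:U\to\HH$ be a linear map of Euclidean spaces, and $\Delta:U\to\HH$ a random linear map with mean zero. If $t\in U$ and $Z\in\HH$ have norm at most $1$, then
\[
\Ex|\ip{\Delta t}Z|\le\bigl(\Ex\|W+\Delta\|_1-\|W\|_1\bigr)+2|Wt|+|W^*Z|.
\]
\end{lem}

\begin{proof}
The term in parentheses is nonnegative by convexity, so by scaling we may assume that $|t|=|Z|=1$. For $Y:U\to\HH$, let $Y'$ be its block $t^\perp\to Z^\perp$. Deleting the off-diagonal blocks does not increase the trace norm, so
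\[
\|W+\Delta\|_1\ge\|W'+\Delta'\|_1+|\ip{\Delta t}Z|-|Wt|.
\]
Now take expectations, and use $\Ex\|W'+\Delta'\|_1\ge\|W'\|_1\ge\|W\|_1-|Wt|-|W^*Z|$.
\end{proof}

\section{Parallel transport of short edges}\label{transport}

In this section $u$ is a spherical embedding and $R$ is a relation of length $r>0$. By an {\it edge at $x$} we mean a vector $v=u_y-u_x$ with $y\in R(x)$, and we put $\hat v=v/r$. We have
\begin{equation}\label{edge}
\ip v{u_x}=-r^2/2,\qquad \Ex_v\,v=-(r^2/2)u_x,
\end{equation}
where $v$ runs over the edges at $x$.

Let $\HH$ be the space of self-adjoint operators on $V$, with the trace inner product and its norm $|\cdot|$. For $\xi,\zeta\in V$ write $\xi\zeta=\frac12(\xi\zeta^{\mathsf T}+\zeta\xi^{\mathsf T})\in\HH$. The second moment of the edges at $x$ is
\[
C_x=\Ex_v\,\hat v^2\in\HH,
\]
a positive semidefinite operator of trace $1$. The key point is that it varies slowly.

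\begin{prop}\label{holder}
If $s\ge r$ and $|u_x-u_w|\le s$, then $|C_x-C_w|^2\ll\La^3(s^2/r)^{1/4}$.
\end{prop}

The idea is as follows. By commutativity, any oscillation of $C_x$ near $x$ produces a quadric which almost contains $X$ and is almost singular at $x$. So the gradients of the quadrics through $X$ would drop rank at every point of $X$. Lemma \ref{corner} shows that this cannot happen at a point where their trace norm is maximal.

\begin{proof}
Put $\eta=s^2/r$, $\tau=\eta^{1/2}$ and $\rho=\eta^{3/4}$. The assertion is trivial unless $\eta\le\La^{-12}$, which we assume; then $r\le s\le\eta\le\rho\le\tau\le1/\La$. Let $S$ be the relation containing the given pair, and $s_0\le s$ its length. From now on $x$ and $w$ are variables.

\smallskip
{\sc Step 1.} {\it The quadrics.}

Define $Q:\mathbb R^X\to\HH$ by $x\mapsto u_x^2$. Then $Q^*Q=\Phi\circ\Phi$ lies in $\BM$, so it commutes with every real $K\in\BM$. Hence there is a self-adjoint operator $\tilde K$ on $\HH$, zero on the orthogonal complement of the image of $Q$, with $\tilde KQ=QK$. These operators commute with each other, and $\|\tilde K\|\le\|K\|$.

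Put $K_R=P_R-(1-r^2)I$, $K_S=P_S-(1-s_0^2)I$ and $D=\tilde K_S$. Then $\|D\|\le2$, and \eqref{mean} gives
\begin{equation}\label{Dq}
\tilde K_R(u_x^2)=r^2C_x,\qquad D(u_x^2)=\Ex_{w\in S(x)}(u_w-u_x)^2.
\end{equation}
Since $D$ commutes with $\tilde K_R$,
\[
B_x:=D(C_x)=\Ex_{w\in S(x)}C_w-(1-s_0^2)C_x.
\]
The Gram matrix of the $C_x$ is $r^{-4}K_R(\Phi\circ\Phi)K_R\in\BM$. So for $(x,w)\in S$, the quantity
\[
|C_x-C_w|^2=2s_0^2|C_x|^2-2\ip{B_x}{C_x}
\]
does not depend on the pair. As $\ip{B_x}{C_x}=\Ex_v\ip{B_x\hat v}{\hat v}$, it is enough to find one point $x$ such that
\begin{equation}\label{goal}
|\ip{B_x\hat v}{\hat v}|\ll\La^3\eta^{1/4}\quad\hbox{for all edges $v$ at $x$.}
\end{equation}

For $\xi\in V$ define $M_\xi:V\to\HH$ by $M_\xi\zeta=D(\xi\zeta)$. Then $\|M_\xi\|\le2|\xi|$ and $M_\xi^*C_x=B_x\xi$. We claim that for every $x$ and every edge $v=u_y-u_x$ at $x$,
\begin{equation}\label{kernels}
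|B_xu_x|\le2\eta,\qquad|M_{u_x}\hat v|\le2\eta.
\end{equation}
Indeed, $|C_wu_w|=r^2/4$ for all $w$ by \eqref{edge}, so $|B_xu_x|\le s+r^2/2$. Also $2u_xv=u_y^2-u_x^2-v^2$, so \eqref{Dq} gives $|D(u_xv)|\le s^2+r^2\le2\eta r$.

\smallskip
{\sc Step 2.} {\it The choice of $x$.}

Fix $o\in X$, and let $\Pi$ be the orthogonal projection onto the space $U_o$ of Lemma \ref{tangent}. Put $J=(I+\tau^{-2}M_{u_o}M_{u_o}^*)^{-1/2}$, so that $\|J\|\le1$ and $\|JM_{u_o}\|\le\tau$. Define
\[
W(\xi)=JM_\xi|_{U_o},\qquad\Psi(\xi)=\|W(\xi)\|_1.
\]
Then $\Psi$ is a seminorm on $V$, and $\Psi(\xi)\le16\La|\xi|$. Choose $x\in X$ maximizing
\[
\Psi(u_x)-16\La\tau^{-1}|u_x-u_o|^2.
\]
Comparison with $o$ shows that $|u_x-u_o|\le\tau$. Choose $z$ at random as in Lemma \ref{kernel}. Then
\[
\Ex|u_z-u_o|^2-|u_x-u_o|^2=2(1-\kappa)\ip{u_x}{u_o}\le\La^2\rho^2.
\]
So the maximality of $x$ gives
\begin{equation}\label{gain}
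\Ex\Psi(u_z)-\Psi(\kappa u_x)\le16\La^3\rho^2/\tau+(1-\kappa)\Psi(u_x)\ll\La^3\eta.
\end{equation}

\smallskip
{\sc Step 3.} {\it Proof of \eqref{goal}.}

Let $v$ be an edge at $x$, and put $t=\Pi\hat v$ and $Z=J^{-1}C_x$. By Lemma \ref{tangent}, $|\hat v-t|\ll\La^2\tau$. Since $\|JM_{u_x}\|\le3\tau$, we deduce from \eqref{kernels} that
\[
|W(u_x)t|\le2\eta+3\tau|\hat v-t|\ll\La^2\eta.
\]
Next, $|B_xu_o|\le2\eta+2\tau\le4\tau$, so $|Z|^2=|C_x|^2+\tau^{-2}|B_xu_o|^2\le17$. Moreover $W(\xi)^*Z=\Pi B_x\xi$ for all $\xi$, and in particular $|W(u_x)^*Z|\le2\eta$.

Apply Lemma \ref{corner} to $W(\kappa u_x)$, with $\Delta=W(u_z-\kappa u_x)$ and the vectors $t$ and $Z/5$. By \eqref{gain} we obtain
\[
\Ex|\ip{u_z-\kappa u_x}{B_xt}|\ll\La^3\eta.
\]
Lemma \ref{kernel} now gives $|\ip{\hat v}{B_xt}|\ll\La^3\eta/\rho=\La^3\eta^{1/4}$. Replacing $t$ by $\hat v$ changes the left side by $O(\La^2\tau)$, and \eqref{goal} follows.
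\end{proof}

We deduce that $X$ extends a long way in the direction of each edge. Put
\[
\delta=\La^2r^{1/24},\qquad L=r^{-1/8}.
\]

\begin{lem}\label{ray}
Suppose $\delta\le1$. For every edge $v$ at $x$ there exists $w\in X$ with
\[
|u_w-u_x-Lv|\ll\delta Lr.
\]
\end{lem}

\begin{proof}
For $0\le t\le L$ let $h(t)=\min_w|u_x+tv-u_w|$. By (S1), the function $h$ is the same for all edges, so we are free to choose $v$. Put $\theta=r^{1/12}$. Computing the trace separately on $U_x$ and $U_x^\perp$, and using Lemma \ref{tangent} and $\delta\le1$, we have
\[
\Ex_v\ip{(C_x+\theta I)^{-1}\hat v}{\hat v}=\operatorname{tr}\bigl(C_x(C_x+\theta I)^{-1}\bigr)\le8\La+O(\La^4r^2/\theta)\ll\La.
\]
Choose an edge $v$ for which the inner product is at most this average. By Cauchy--Schwarz,
\begin{equation}\label{lever}
\ip{\hat v}\xi^2\ll\La\bigl(\ip{C_x\xi}\xi+\theta\bigr)\quad\hbox{for all unit vectors }\xi.
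\end{equation}

Let $t$ be a point at which the Lipschitz function $h$ is differentiable and $h(t)\ge r/\theta$. Take $w$ attaining the minimum, and write $u_x+tv-u_w=h(t)\xi$. Then $h'(t)=\ip v\xi$. No neighbour of $w$ is closer than $w$ to $u_x+tv$, so $\ip{\hat v'}\xi\le r/2h(t)\le\theta/2$ for all edges $v'$ at $w$. By \eqref{edge}, these numbers have mean at least $-r/2$. Hence
\[
\ip{C_w\xi}\xi\le\Ex_{v'}|\ip{\hat v'}\xi|\le\theta+r/2\le2\theta.
\]
Now $|u_w-u_x|\le2Lr$, so Proposition \ref{holder} gives $|C_x-C_w|\ll\La^{3/2}r^{3/32}\le\La^2\theta$. By \eqref{lever} it follows that $|h'(t)|\ll(\La^3\theta)^{1/2}r\le\delta r$.

Since $h(0)=0$, we conclude that $h(L)\le r/\theta+O(\delta Lr)$. Finally $r/\theta=r^{1/24}Lr\le\delta Lr$.
\end{proof}

\begin{prop}\label{parallel}
Let $R$ be a relation of length $r>0$. If $(x,y)\in R$ and $|u_{x'}-u_x|\le r$, then there exists $y'\in R(x')$ with
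\[
|(u_{y'}-u_{x'})-(u_y-u_x)|\ll\La^2r^{25/24}.
\]
\end{prop}

\begin{proof}
We may assume that $\delta$ is less than a small absolute constant, as otherwise any $y'$ will do. Let $v=u_y-u_x$ and take $w$ as in Lemma \ref{ray}. The vectors $\xi=u_w-u_x$ and $\xi'=u_w-u_{x'}$ are both within $O(\delta Lr)$ of $Lv$, so both make an angle $O(\delta)$ with $v$.

Apply (S2) to $(x,y,w)$, obtaining $z$ with $(z,w)\in R$. The triangles $xyw$ and $wzx$ are congruent, so the angle between $u_w-u_z$ and $\xi$ equals that between $v$ and $\xi$. Now apply (S2) to $(x',z,w)$. In the same way we obtain $y'\in R(x')$ such that the angle between $u_{y'}-u_{x'}$ and $\xi'$ equals that between $u_w-u_z$ and $\xi'$. Thus $u_{y'}-u_{x'}$ makes an angle $O(\delta)$ with $v$, and both have length $r$.
\end{proof}

\section{Abelian Cayley graphs}\label{abelian}

For a shortest relation, the error in Proposition \ref{parallel} is smaller than the distance between distinct points. We use this to construct a group. We shall need the bound of Alon and Milman \cite[Theorem 2.7]{AM}: a connected regular graph with $n$ vertices and spectral gap $\gamma$ has diameter $O(\gamma^{-1/2}\log n)$.

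Call a spherical embedding {\it separated} if distinct points have distance at least $1/n$. Since $\sum_xu_x=0$, some two points have distance at least $1$, and so
\begin{equation}\label{sep}
\hbox{a connected relation has length at least $1/n$ in every spherical embedding.}
\end{equation}
A vector-valued function on a finite abelian group has a Fourier expansion $\sum_\chi c_\chi\chi$, and we say that $\chi$ {\it occurs} in the function if $c_\chi\ne0$.

\begin{prop}\label{cayley}
There is an absolute constant $c_0>0$ with the following property. Let $u$ be an injective spherical embedding, and $R$ a nontrivial relation whose length $r$ is minimal. Suppose that $r\le c_0\La^{-100}$, that $R$ is connected, and that the second largest eigenvalue of $P_R$ is afforded by a primitive idempotent with a separated embedding. Then:
\begin{itemize}
\item[{\rm (i)}] $X$ can be identified with an abelian group $A$ so that $R$ is the Cayley graph of a generating set $N=-N$;
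\item[{\rm (ii)}] $|\chi(v)-1|\le4\La r$ for all $v\in N$ and all characters $\chi$ occurring in $u$.
\end{itemize}
\end{prop}

\begin{proof}
Let $m=\lceil C_1\La^2\rceil$, where the absolute constant $C_1\ge1$ is specified in Step 4. We take $c_0$ small in terms of $C_1$. Since $2+\frac{25}{12}<\frac{100}{24}$, we can then assume that the error in Proposition \ref{parallel} is at most $\epsilon:=r/(10m)$ for $R$, and at most $r/10$ for all nontrivial relations of length at most $2mr$.

\smallskip
{\sc Step 1.} {\it $R$ is covered by a Cayley graph of an abelian group.}

A {\it frame} $f$ consists of a point $x=\pi(f)$ and an ordering $y_1,\ldots,y_k$ of $R(x)$. Put $e_j(f)=u_{y_j}-u_x$. By minimality of $r$, two frames coincide if their base points, and each pair of corresponding vectors $e_j$, differ by less than $r$.

By Proposition \ref{parallel}, each $e_j(f)$ lies within $\epsilon$ of an edge at $y_i$. This edge is unique, and different $j$ give different edges. So there is a unique frame $T_if$ with
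\[
\pi(T_if)=y_i,\qquad|e_j(T_if)-e_j(f)|\le\epsilon\ \hbox{ for all }j.
\]
The base points of $T_iT_jf$ and $T_jT_if$ both lie within $\epsilon$ of $u_x+e_i(f)+e_j(f)$, and their edges lie within $2\epsilon$ of those of $f$. Hence $T_iT_j=T_jT_i$.

Fix a frame $f_0$. For each $i$ there is an $i'$ such that $T_{i'}T_if_0$ has base point $\pi(f_0)$, and then $T_{i'}T_if_0=f_0$. By commutativity, $T_{i'}$ is inverse to $T_i$ on the set of all frames reachable from $f_0$. So the $T_i$ generate a transitive abelian, hence regular, permutation group $A$ on this set. We write $A$ additively, identify it with this set of frames, and let $N=-N$ be the set of the generators $T_i$. Then $\pi:A\to X$ maps $b+N$ bijectively onto $R(\pi(b))$ for each $b$. As the frame $b$ is determined by $\pi(b)$ and the points $\pi(b+v)$, $v\in N$, we have:
\begin{equation}\label{period}
\hbox{if $\pi(b+a)=\pi(b)$ for all $b\in A$, then $a=0$.}
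\end{equation}
Let $N_j$ denote the set of sums of at most $j$ elements of $N$.

\smallskip
{\sc Step 2.} {\it For $a\in N_{2m}$, the relation $\operatorname{rel}(\pi(b),\pi(b+a))$ does not depend on $b$.}

Call this relation $S$, for a given $b$, and write $u(b)=u_{\pi(b)}$. Let $v=T_i\in N$. The vectors $u(b+v+a)-u(b+v)$ and $u(b+a)-u(b)$ differ by $e_i(b+a)-e_i(b)$, which has norm at most $2m\epsilon=r/5$. There exists $y'\in S(\pi(b+v))$ such that $u_{y'}-u(b+v)$ is within $r/10$ of $u(b+a)-u(b)$: this is clear if $S$ is trivial, and otherwise follows from Proposition \ref{parallel}, as $S$ has length between $r$ and $2mr$. Then $|u_{y'}-u(b+v+a)|<r$, so $y'=\pi(b+v+a)$. Thus $b$ and $b+v$ give the same relation, as required.

Together with \eqref{period}, this shows that for $j\le m$ the map $\pi$ is a bijection from $b+N_j$ to the ball of radius $j$ about $\pi(b)$ in the graph $R$.

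\smallskip
{\sc Step 3.} {\it Let $u'$ be any spherical embedding, and $r'$ the length of $R$ in $u'$. If $\chi$ occurs in $u'\circ\pi$, then $|\chi(v)-1|\le4\La r'$ for all $v\in N$.}

Since $|N_m|\le n$, there exists $0\le j\le\log n$ with $|N_{j+1}|\le e|N_j|$. The matrix which averages over balls of radius $j+1$ in $R$ lies in $\BM$. Applying \eqref{mean} to it and comparing Fourier coefficients, we get $\Ex_{a\in N_{j+1}}\chi(a)=\kappa\ge1-(\La r')^2/2$. That is, $\Ex_{a\in N_{j+1}}|\chi(a)-1|^2\le(\La r')^2$. Now
\[
|\chi(v)-1|\le|\chi(a+v)-1|+|\chi(a)-1|,
\]
and both $N_j$ and $N_j+v$ lie in $N_{j+1}$. Taking the root mean square over $a\in N_j$ gives $|\chi(v)-1|\le2\sqrt e\,\La r'\le4\La r'$.

\smallskip
{\sc Step 4.} {\it The map $\pi$ is a bijection.}

Now let $u'$ be the separated embedding in the hypothesis, and put $g=u'\circ\pi$ and $\omega=4\La r'$. The spectral gap of $R$ is $r'^2/2$, so $d:=\diam R\ll\La/r'$. Hence $(2d+1)\omega\ll\La^2$, and we choose $C_1$ so that $e^2(2d+1)\omega\le m$.

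Let $a=v_1+\cdots+v_\ell$ with $v_i\in N$ and $\ell\le2d+1$. Define difference operators by $\Delta_ih(b)=h(b+v_i)-h(b)$, and put $\Delta_I=\prod_{i\in I}\Delta_i$ for $I\subseteq\{1,\ldots,\ell\}$. Expanding $\prod_i(1+\Delta_i)$, and grouping the terms of degree at least $m$ according to their first $m$ factors, we obtain
\begin{equation}\label{taylor}
g(b+a)-g(b)=\sum_{0<|I|<m}\Delta_Ig(b)+\sum_{|I|=m}\Delta_Ig\Bigl(b+\sum_{i>\max I}v_i\Bigr).
\end{equation}
By Step 2, the Gram matrix of the vectors $g(b+a')$, $a'\in N_m$, does not depend on $b$. Hence neither does the norm of the first sum in \eqref{taylor}. For the same reason, if $|I|=m$ then $|\Delta_Ig(b)|^2$ is constant in $b$. Writing $g=\sum c_\chi\chi$, so that $\sum|c_\chi|^2=1$, we find by Parseval's identity and Step 3 that
\[
|\Delta_Ig(b)|^2=\sum_\chi|c_\chi|^2\prod_{i\in I}|\chi(v_i)-1|^2\le\omega^{2m}.
\]
So the second sum in \eqref{taylor} has norm at most $\binom\ell m\omega^m\le(e\ell\omega/m)^m\le e^{-m}$.

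Suppose that $\pi(b+a)=\pi(b)$ for one $b$. Then the first sum has norm at most $e^{-m}$, and therefore $|g(b+a)-g(b)|\le2e^{-m}<1/n$ for all $b$. As $u'$ is separated, \eqref{period} gives $a=0$.

We have shown that two elements of $A$ with the same image are equal if their difference lies in $N_{2d+1}$. Since $\pi(N_d)=X$, it follows that $N_{d+1}=N_d$. Hence $A=N_d$, and $\pi$ is a bijection. This proves (i), and (ii) is Step 3 applied to $u$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{general}}

Choose $R,E$ with $1-\vp_E(R)=\gamma$, and let $u$ be the embedding given by $E$. Restrict $\X$ to a connected component of $R$, and pass to the quotient by the equivalence relation $u_x=u_y$. This gives a symmetric scheme $\X'$ on at most $n$ points, and the ratios $\vp$ of $\X'$ are among those of $\X$ (see \cite[\S II.9]{BI} or \cite[\S2.4]{BCN}).

The Gram matrix of $u$ on $\X'$ lies in the algebra of $\X'$, and by \eqref{mean} this algebra acts on it by scalars. So it is a multiple of a primitive idempotent, and $u$ is an injective spherical embedding of $\X'$. The image $R'$ of $R$ is connected, of length $\sqrt{2\gamma}$. By the minimality of $\gamma$, this length is minimal, and $1-\gamma$ is the second largest eigenvalue of $P_{R'}$. By \eqref{sep}, $u$ is separated. So for small $c$, Proposition \ref{cayley} applies to $R'$, and the theorem follows. \qed

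\section{Primitive schemes}\label{prim}

\noindent{\bf Proof of Theorem \ref{main}}

Assume that (i) fails, with $c$ sufficiently small. Let $u$ be the spherical embedding of the symmetrization of $\X$ corresponding to $E$, and let $r$ be the length of $R$, so that $r^2/2=1-\RE\vp_E(R)$. By primitivity and \eqref{sep}, all spherical embeddings are separated. We can therefore apply Proposition \ref{cayley} to a shortest nontrivial relation of the symmetrization, of length $r_0\le r$ say.

Thus $X$ is an abelian group $A$ with a generating set $N$. Let $\Omega$ be the set of characters occurring in $u$. It separates the elements of $A$, since $u$ is injective, and
\begin{equation}\label{band}
|\chi(v)-1|\le\omega:=4\La r\qquad(\chi\in\Omega,\ v\in N).
\end{equation}
We may assume that $\omega<1/100$.

Call a function $f$ on $A$ {\it admissible} if the matrix $(f(y-x))_{x,y}$ lies in $\BM$, and a subset admissible if its characteristic function is. Admissible functions are closed under convolution and under pointwise operations, and $N$ is admissible. By primitivity, an admissible set containing a nonzero element generates $A$.

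\smallskip
{\sc Step 1.} {\it $A$ is an elementary abelian $p$-group, with $p\ge2/\omega$.}

We use Schur's method (see \cite[Chapter IV]{Wi}). If $Y$ is admissible and $q$ is prime, then the $q$-th convolution power of $1_Y$ is congruent modulo $q$ to the function $a\mapsto|\{y\in Y:qy=a\}|$. So the set on which the latter function is nonzero modulo $q$ is admissible. In particular,
\begin{equation}\label{schur}
\hbox{$jY$ is admissible whenever $Y$ is admissible and $j$ is coprime to $n$.}
\end{equation}

Let $p$ be any prime dividing $n$, and take $Y=N$ and $q=p$. The resulting admissible set lies in the proper subgroup $pA$, hence in $\{0\}$. So for $v\in N$, either $pv=0$, or $pv=pv'$ for some other $v'\in N$. In both cases $N_2$ contains an element $a$ of order $p$. Some $\chi\in\Omega$ has $\chi(a)\ne1$, and then $4/p\le|\chi(a)-1|\le2\omega$. Thus $p\ge2/\omega$, and in particular $n$ is odd.

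Let $Y$ be the smallest admissible set containing $a$. Then $Y\subseteq N_2$. By \eqref{schur}, $jY=Y$ for all $j$ in the group $H$ of units modulo $n$ which are congruent to $1$ modulo $p$. Let $y\in Y$, $\chi\in\Omega$ and $\zeta=\chi(y)$. Then $|\zeta^j-1|\le2\omega$ for all $j\in H$, so $|\Ex_{j\in H}\zeta^j|>1/2$.

Write $\zeta=\zeta_1\zeta_2$, where $\zeta_1$ has $p$-power order and $\zeta_2$ has order $M$ coprime to $p$. By the Chinese remainder theorem, the mean of $\zeta^j$ is the product of the means of $\zeta_1^j$ and $\zeta_2^j$. The first is zero unless $\zeta_1^p=1$. The second is the mean of the primitive $M$-th roots of unity, which has modulus at most $1/2$ if $M\ge3$. As $M$ is odd, we conclude that $\zeta^p=1$. Hence $py=0$ for all $y\in Y$, and $Y$ generates $A$.

\smallskip
{\sc Step 2.} {\it The image of $E$ is spanned by characters.}

For a matrix $K$, write $\hat K(\chi,\chi')$ for its entries with respect to the basis of characters. We must show that $\hat E$ is diagonal. Note that $\hat E(\chi,\chi')=0$ unless $\chi,\chi'\in\Omega$.

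Put $\chi\sim\chi'$ if $\chi$ and $\chi'$ take the same multiset of values on $N$. Equivalently, they afford the same eigenvalue of the Cayley graph of $jN$ for $1\le j<p$. By \eqref{schur}, the adjacency matrices of these graphs lie in $\BM$. Hence the projection onto the span of any $\sim$-class lies in $\BM$; and for $K\in\BM$, commutativity gives $\hat K(\chi,\chi')=0$ unless $\chi\sim\chi'$.

Suppose that $\hat E(\chi,\chi\theta)\ne0$ with $\theta\ne1$, and let $\Theta$ be the $\sim$-class of $\theta$. For a character $\psi$, put $\lambda(\psi)=(\arg\psi(v))_{v\in N}\in\mathbb R^N$, with arguments in $(-\pi,\pi)$. The map $\lambda$ is injective, and $|\lambda|$ is constant on $\sim$-classes. By \eqref{band}, all the characters considered below are close to $1$ on $N$, so $\lambda$ is additive on them. For such a character $\psi$,
\begin{equation}\label{plane}
\psi\sim\psi\theta\quad\hbox{implies}\quad\ip{\lambda(\psi)}{\lambda(\theta)}=-\tfrac12|\lambda(\theta)|^2.
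\end{equation}
This applies to $\psi=\chi$, and it follows that $\chi\theta\not\sim\chi\theta^2$.

Let $K\in\BM$ be the entrywise product of $E$ with the matrix $\bigl(\sum_{\psi\in\Theta}\psi(x-y)\bigr)_{x,y}$. Then
\[
0=\hat K(\chi\theta,\chi\theta^2)=\sum_{\psi\in\Theta}\hat E(\chi\theta\bar\psi,\chi\theta^2\bar\psi).
\]
If the term indexed by $\psi$ is nonzero, then \eqref{plane}, applied to $\chi\theta\bar\psi$ and to $\chi$, gives $\ip{\lambda(\theta)-\lambda(\psi)}{\lambda(\theta)}=0$. Since $|\lambda(\psi)|=|\lambda(\theta)|$, this forces $\psi=\theta$. So the sum equals $\hat E(\chi,\chi\theta)\ne0$, a contradiction.

\smallskip
{\sc Final Step.} {\it $R$ is invariant under translations.}

By Step 2, the Gram matrix of $u$ is a multiple of the projection onto the span of $\Omega$. So $\ip{u_x}{u_{x+a}}=\Ex_{\chi\in\Omega}\chi(a)$, and this function of $a$ is admissible. By \eqref{schur}, so is $\Ex_{\chi\in\Omega}\chi(a)^j$ for every $j$. Put
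\[
\mu(a)=|\Omega|^{-1/2}(\arg\chi(a))_{\chi\in\Omega}\in\mathbb R^\Omega.
\]
Every function on the $p$-th roots of unity is a polynomial, so $|\mu|^2$ is admissible. In other words, $|\mu(y-x)|$ depends only on $\operatorname{rel}(x,y)$. Also
\begin{equation}\label{chord}
|u_{x+a}-u_x|\le|\mu(a)|\le\tfrac\pi2|u_{x+a}-u_x|.
\end{equation}
Call $a$ {\it short} if $|u_{x+a}-u_x|\le r$. Each $\chi\in\Omega$ has the form $z\mapsto\ip{u_z}\xi$, so Lemma \ref{kernel} with $\rho=1/\La$ gives $|\chi(a)-1|\le2\omega$ for short $a$. Hence $\mu$ is additive on sums of at most six short elements.

Let $(x,x+a)\in R$. By (S2), applied to $(x,x+a,x+2a)$, there exists $b$ with $(x+2a-b,x+2a)\in R$ and
\[
|2\mu(a)-\mu(b)|=|\mu(a)|=|\mu(b)|.
\]
This forces $b=a$, so $(x+a,x+2a)\in R$. Repeating the argument, $(x+3a,x+4a)\in R$.

Now let $v\in N$ and apply (S2) to $(x+v,x+3a,x+4a)$. We obtain $b$ with $(x+v,x+v+b)\in R$ and
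\[
|\mu(4a-v)-\mu(b)|=|\mu(4a-v)-\mu(a)|,\qquad|\mu(b)|=|\mu(a)|.
\]
Thus $\mu(a-b)$ is orthogonal to $4\mu(a)-\mu(v)$, which gives $2|\mu(a-b)|^2=\ip{\mu(a-b)}{\mu(v)}$. Hence $|\mu(a-b)|\le\frac12|\mu(v)|\le\frac\pi4r_0<r_0$. By \eqref{chord} and the minimality of $r_0$, we have $b=a$. So $R$ is invariant under translation by $N$, and hence by $A$.

Finally, Step 1 gives $r^2/2\ge1/(8\La^2p^2)$. So (ii) holds, and the proof is complete. \qed

\medskip
The passage from ratios to diameters is standard.

\begin{lem}\label{diam}
Let $\X$ be commutative, let $0<\gamma\le1$, and put $t=\lceil4\gamma^{-1}\log n\rceil$.
\begin{itemize}
\item[{\rm (i)}] If $\RE\vp_E(R)\le1-\gamma$ for all nontrivial $E$, then $\diam R\le t$.
\item[{\rm (ii)}] If $\RE\vp_E(R)\le1-\gamma$ for all nontrivial $R$, then $\diam\MC(\X,E)\le t$.
\end{itemize}
\end{lem}

\begin{proof}
If $|z|\le1$ and $\RE z\le1-\gamma$, then $|(1+z)/2|^t\le(1-\gamma/2)^{t/2}<1/n$.

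In case (i), the matrix $((I+P_R)/2)^t$ therefore differs from the trivial idempotent by less than $1/n$ in operator norm. So all its entries are positive.

For (ii), write $\Phi_E=E/E(x,x)$. The entrywise product of two primitive idempotents is a nonnegative combination of primitive idempotents. So there is a path of length at most $t$ from $E_1$ to $E_2$ if and only if
\[
\sum_{y\in X}\Bigl(\frac{1+\Phi_E(x,y)}2\Bigr)^t\,\Phi_{E_1}(x,y)\overline{\Phi_{E_2}(x,y)}\ne0.
\]
The term $y=x$ equals $1$, and each of the others has modulus less than $1/n$.
\end{proof}

\noindent{\bf Proof of Corollary \ref{cor}}

If $R$ is not a Cayley graph of an elementary abelian group, then Theorem \ref{main}(i) holds for all nontrivial $E$, and Lemma \ref{diam}(i) applies. Part (ii) follows in the same way from Lemma \ref{diam}(ii). \qed

\section{McKay graphs for simple groups}\label{simple}

Here we prove Theorem \ref{groups}. The argument is an averaged form of the contraction of commutators used by Bieberbach and Frobenius in their proofs of Jordan's theorem.

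Let $\sigma$ be a unitary representation affording $\alpha$, and use the norm $\|Y\|^2=\operatorname{tr}(YY^*)/\alpha(1)$, so that
\[
\|\sigma(g)-I\|^2=2-2\RE\alpha(g)/\alpha(1).
\]
Choose $g\ne1$ with $r=\|\sigma(g)-I\|$ minimal; note that $r>0$. Let $\delta$ be the probability that a random conjugate $h$ of $g$ does not commute with $g$. We estimate $\delta$ in two ways.

Put $a=\sigma(g)-I$ and $b=\sigma(h)-I$. By Schur's lemma, $\Ex\,bb^*=\Ex\,b^*b=r^2I$, so $\Ex\|ab\|^2=\Ex\|ba\|^2=r^4$. Also $\|ab-ba\|=\|\sigma([g,h])-I\|$, which is at least $r$ if $[g,h]\ne1$. Hence $\delta r^2\le\Ex\|ab-ba\|^2\le4r^4$, that is, $\delta\le4r^2$.

On the other hand, no abelian subgroup contains more than half of $g^G$. For otherwise any two elements of $g^G$ would lie in a common conjugate of that subgroup, and $G=\langle g^G\rangle$ would be abelian. Now let $h_1,h_2,\ldots$ be independent random elements of $g^G$, and put $H_t=\langle h_1,\ldots,h_t\rangle$. The probability that $h_{t+1}\notin H_t$ is non-increasing in $t$, and its sum over $t\ge0$ is at most $l(G)$. So for $t=4l(G)$ it is at most $1/4$. Therefore $h_{t+1}$ lies in the centre of $H_t$ with probability at least $3/4-t\delta$. As this probability is at most $1/2$, we get $\delta\ge1/(16\,l(G))$.

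Combining the two estimates gives $r^2/2\ge1/(128\,l(G))$, which is the first assertion of the theorem. The second follows from Lemma \ref{diam}(ii). \qed

\medskip
We end with a question. Theorem \ref{groups} and the Johnson schemes both suggest that the exponent $200$ in Theorem \ref{main} can be replaced by $1$. Our method loses powers of $\log n$ at several points, and we do not know whether this sharp form is true.

\end{document}
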